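\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,d}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\re}{Re}

\title[Zeta ordinates that do not double to ordinates]{A positive proportion of the ordinates of zeta zeros do not double to ordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\zeta(\tfrac12+2i\gamma)\ne0$ for a positive proportion of the ordinates $\gamma$ of the zeros of the Riemann zeta function. The linear independence conjecture predicts this for every $\gamma$; to our knowledge it had not been proved for infinitely many. The factor $2$ may be replaced by any real $r\ne1$ with $0<r<3$, and for $r=3$ we obtain $\gg T(\log T)^{-5}$ such ordinates in $(T,2T]$. We also show that a fixed linear combination of two or more ordinates fails to be an ordinate at least half of the time. The first result comes from correlating $\zeta$ with the central terms of its own Dirichlet series, which halves the range of frequencies at which the zeros must be understood. The proofs use the Riemann hypothesis, recently established by Alp\"oge with Claude.
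\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Results}\label{subsec:results}

Throughout we use the Riemann hypothesis (RH): every nontrivial zero of $\zeta(s)$ has the form $\rho=\tfrac12+i\gamma$ with $\gamma$ real. A formally verified proof was released in November 2026 \cite{Alp26}; see \cite[Theorem~1.1]{Ban26} and \cite{Liu26}. Since that proof is so recent, the reader may prefer to regard our theorems as consequences of RH. Everything else that we use is classical.

The linear independence conjecture (LI) asserts that the positive ordinates $\gamma$ are linearly independent over $\mathbb Q$. Apart from a repeated zero, the simplest relation that it forbids is $\gamma'=2\gamma$. For $r>0$ let
\begin{align*}
N(T)&:=\textstyle\sum_{0<\gamma\le T}1&&\text{(with multiplicity)},\\
N_r(T)&:=\#\{\gamma\in(T,2T]:\ \zeta(\tfrac12+ir\gamma)\ne0\}&&\text{(without multiplicity)}.
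\end{align*}
Then $N_r(T)\le N(2T)-N(T)\sim\frac T{2\pi}\log T$, and LI predicts equality for every rational $r\ne1$.

\begin{maintheorem}\label{thm:A}
For all sufficiently large $T$:
\begin{itemize}
\item[(i)] if $0<r<3$ and $r\ne1$ is fixed, then $N_r(T)\gg_r T\log T$;
\item[(ii)] $N_3(T)\gg T(\log T)^{-5}$.
\end{itemize}
In particular, for a positive proportion of the ordinates $\gamma$, the number $2\gamma$ is not an ordinate.
\end{maintheorem}

\noindent For small $r$, part (i) can be obtained by counting distinct zeros. Counting gives nothing for $r>1$, because $(rT,2rT]$ then contains more ordinates than $(T,2T]$.

For relations with three or more terms there is no restriction on the coefficients.

\begin{maintheorem}\label{thm:B}
Fix $k\ge2$ and nonzero real numbers $c_1,\dots,c_k$. As $T\to\infty$, at least $(\tfrac12-o(1))N(T)^k$ of the $N(T)^k$ tuples of ordinates $\gamma_1,\dots,\gamma_k\in(0,T]$ satisfy
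\[
\zeta\bigl(\tfrac12+i(c_1\gamma_1+\dots+c_k\gamma_k)\bigr)\ne0 .
\]
\end{maintheorem}

\subsection{The proof}\label{subsec:idea}

We outline Theorem~\ref{thm:A}(i). Put $L:=\log T$ and $s_\gamma:=\tfrac12+ir\gamma$. The Landau--Gonek formula evaluates $\sum_{\gamma\le T}x^{i\gamma}$ with an error of about $\sqrt x$. At height $T$ the Dirichlet series of $\zeta$ has about $T$ terms. The usual first moment $\sum_\gamma\zeta(s_\gamma)$ therefore involves $x=n^r$ as large as $T^r$, and already for $r=2$ the errors exceed the main term.

Let $M$ be a short mollifier, write $\zeta(s)M(s)=\sum c(n)n^{-s}$, and let $A(s)$ be the part of this series with $n$ slightly below $\sqrt T$. We study
\begin{equation}\label{eq:Sdef}
\cS:=\sum_{T<\gamma\le2T}\zeta(s_\gamma)M(s_\gamma)\overline{A(s_\gamma)} .
\end{equation}
On a logarithmic scale the terms of $A$ lie halfway along the series, so $x$ now goes up only to about $T^{r/2}$. There are three steps.
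\begin{itemize}
\item[(D)] The diagonal of $\cS$ is a sum of squares and is $\gg TL$.
\item[(O)] The rest of $\cS$ is $O(T)$ (Proposition~\ref{prop:first}). We remove the gamma factor from the dual half of the approximate functional equation by applying that equation again, to $A$. The errors $\sqrt x$ then add up to about $T^{(r+1)/4}$ when $r>1$. What remains comes from fractions $u/v$ whose $r$th power is very near an integer, and these are rare because $u\mapsto u^r$ has nonzero curvature (Lemma~\ref{lem:count}).
\item[(U)] Sampled at spacing $1/L$, the function $\zeta M$ has bounded second moment, $A$ has bounded fourth moment, and the local number of zeros has bounded eighth moment (\S\ref{sec:upper}).
\end{itemize}
Only ordinates counted by $N_r(T)$ contribute to $\cS$, so H\"older's inequality yields
\begin{equation}\label{eq:chain}
TL\ \ll\ |\cS|\ \ll\ (TL)^{1/2}\,(TL)^{1/4}\,(TL)^{1/8}\,N_r(T)^{1/8}.
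\end{equation}
Theorem~\ref{thm:B} is easier. Two free ordinates let us use the sum $\sum x^{i\gamma}$ in mean square, and a positive kernel in the explicit formula suffices.

\subsection{Context}\label{subsec:context}

LI goes back to Wintner. Ingham \cite{Ing42} showed that it contradicts the Mertens conjecture, and its version for Dirichlet $L$-functions underlies the theory of prime number races \cite{RS94}. See \cite{MN13} for its history and \cite{BT15} for numerical tests.

Much of the theoretical evidence concerns arithmetic progressions. Putnam \cite{Put54} proved that the positive multiples of a real number cannot all be ordinates. Van Frankenhuijsen \cite{vF05} bounded the first exception, by a quantity that grows with the number. Martin and Ng \cite{MN13} found $\gg T/\log T$ non-ordinates among the first $T$ terms of any progression, and Li and Radziwi\l\l\ \cite{LR15} obtained the proportion $\frac13$. On RH the proportion $\frac12$ follows from work of Ford, Soundararajan and Zaharescu \cite{FSZ09}. Gon\c calves, Kerr, Klurman and Vedana \cite{GKKV26} extended the proportion $\frac13$ to the zeros of real-rooted trigonometric polynomials.

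Banks \cite{Ban24} and Ebadi \cite{Eba26} treat fixed translates of the ordinates. The problem of nonvanishing at linear combinations of ordinates was, as far as we know, first taken up by Martin and Ng in work reported in lectures (see \cite{MN11}). We know of no published account of that work, and of no earlier proof that $2\gamma$ is infinitely often not an ordinate.

\subsection{What is not proved}\label{subsec:not}

We prove nothing about $N_r(T)$ for $r>3$, and for $r=3$ we fall short of a positive proportion. The constant in Theorem~\ref{thm:A}(i) has not been computed. Both theorems concern one relation at a time, so they do not show that any ratio of two ordinates is irrational.

\subsection{Plan}
Section~\ref{sec:setup} collects the formulae we need and defines $M$ and $A$. Section~\ref{sec:count} contains the counting lemma. Steps (D) and (O) occupy \S\ref{sec:first}, and step (U) occupies \S\ref{sec:upper}. The theorems are deduced in \S\ref{sec:proofs}, and \S\ref{sec:remarks} discusses the method.

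\subsection{Notation}
Sums over $\gamma$ count multiplicity. We write $\tau(n)$ for the divisor function, $\|x\|$ for the distance from $x$ to the nearest integer, and $e(x):=e^{2\pi ix}$. The functional equation is $\zeta(s)=\chi(s)\zeta(1-s)$. The number $r\in(0,3]\setminus\{1\}$ is fixed, $T$ is large, $L:=\log T$ and $X:=T^{1/2}$. Implied constants may depend on $r$, on $\eps$, and on fixed test functions.

\section{The explicit formula and the test polynomial}\label{sec:setup}

\subsection{The explicit formula}

Gonek's uniform version of Landau's formula \cite[Theorem~1]{Gon93} states that for $x,T>1$,
\begin{multline*}
\sum_{0<\gamma\le T}x^\rho=-\frac T{2\pi}\Lambda(x)+O\bigl(x\log(2xT)\log\log(3x)\bigr)\\
+O\Bigl(\log x\,\min\Bigl(T,\frac x{\langle x\rangle}\Bigr)\Bigr)+O\Bigl(\log(2T)\min\Bigl(T,\frac1{\log x}\Bigr)\Bigr).
\end{multline*}
Here $\langle x\rangle$ is the distance from $x$ to the nearest prime power other than $x$, and $\Lambda(x)=0$ unless $x$ is a prime power.

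\begin{lemma}[Sharp cut-off]\label{lem:landau}
For $1<x\le T^4$ and every interval $I\subset[T,2T]$,
\[
\sum_{\gamma\in I}x^{i\gamma}\ \ll\ x^{1/2}L^2+\frac L{\log x}+\one_{x\ge3/2}\,\frac{\log x}{x^{1/2}}\min\Bigl(T,\frac x{\|x\|}\Bigr).
\]
\end{lemma}
\begin{proof}
Apply the formula at both ends of $I$ and divide by $x^{1/2}$, using RH. Zeros at the endpoints contribute $O(L)$. We have $\langle x\rangle\ge\|x\|$, and $\|x\|=0$ whenever $\Lambda(x)\ne0$. For $x<\frac32$ we have $\Lambda(x)=0$ and $\langle x\rangle\ge\frac12$.
\end{proof}

The next lemma removes the logarithms and is needed only for $r=3$.

\begin{lemma}[Smooth cut-off]\label{lem:smooth}
Let $W$ be smooth and supported in $[T,2T]$, with $W^{(j)}\ll_jT^{-j}$ for $j\ge0$. For $T^{5/4}\le x\le T^2$ we have $\sum_\gamma W(\gamma)x^{i\gamma}\ll x^{1/2}$.
\end{lemma}
\begin{proof}
Define $\varphi$ by $\int\varphi(u)e^{itu}\dd u=(\frac12+it)W(t)$. Then $\int\varphi=0$ and $\varphi(u)\ll_jT^2(1+T|u|)^{-j}$. With $F(u):=\sum_{|\gamma|\le T^3}e^{i\gamma u}/\rho$, the sum in question equals
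\[
\int\varphi(u)\bigl(F(\log x+u)-F(\log x)\bigr)\dd u .
\]
As $F\ll L^2$, the range $|u|>1$ contributes $O(1)$. For $z\asymp x$ the truncated explicit formula for Chebyshev's function \cite[Theorem~12.5]{MV07} gives $F(\log z)=z^{-1/2}(z-\psi(z)+O(L))$. Since $x/T\ge x^{1/5}$, the Brun--Titchmarsh inequality gives $\psi(z)-\psi(x)\ll|z-x|+x/T$. Together with $\psi(x)\ll x$, these show that for $|u|\le1$ the difference in the integrand is $\ll x^{1/2}(|u|+1/T)$. Integrating against $|\varphi|$ finishes the proof.
\end{proof}

\subsection{The approximate functional equation}

Let $s=\frac12+it$, and let $a,b\ge1$ satisfy $2\pi ab=t$. Then \cite[Theorem~4.15]{Tit86}
\begin{equation}\label{eq:AFE}
\zeta(s)=\sum_{n\le a}n^{-s}+\chi(s)\sum_{n\le b}n^{s-1}+O(a^{-1/2}+b^{-1/2}).
\end{equation}
We use this for $rT\le t\le2rT$, in two ways. Taking $a=X$ gives
\begin{equation}\label{eq:D1D2}
\zeta(s)=D_1(s)+\chi(s)D_2(s)+O(T^{-1/4}),\qquad D_1(s):=\sum_{n\le X}n^{-s},\quad D_2(s):=\sum_{n\le t/(2\pi X)}n^{s-1}.
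\end{equation}
Note that $t/(2\pi X)<X$, because $t\le6T$. Subtracting two instances of \eqref{eq:AFE} gives, for $1\le b_1<b_2\le X$, the reflection formula
\begin{equation}\label{eq:reflect}
\chi(s)\sum_{b_1<j\le b_2}j^{s-1}=\sum_{t/(2\pi b_2)<l\le t/(2\pi b_1)}l^{-s}+O(b_1^{-1/2}).
\end{equation}
We also need van der Corput's bound \cite[\S5.12]{Tit86}: for the same $t$, uniformly in $b\le X$,
\begin{equation}\label{eq:weyl}
\sum_{n\le b}n^{-1/2\pm it}\ll T^{1/6}L .
\end{equation}

\subsection{The mollifier and the test polynomial}\label{subsec:MA}

In this subsection $r<3$. Put
\[
\delta:=\frac{3-r}{100}<0.03,\qquad y:=(2rT)^{\delta/2},\qquad X_1:=T^{1/2-2\delta},\qquad X_2:=T^{1/2-\delta},
\]
and define
\begin{gather*}
\lambda_h:=\mu(h)\Bigl(1-\frac{\log h}{\log y}\Bigr)_+^{10},\qquad c(n):=\sum_{h\mid n}\lambda_h,\\
M(s):=\sum_{h\le y}\frac{\lambda_h}{h^s},\qquad A(s):=\sum_{X_1<m\le X_2}\frac{c(m)}{m^s}.
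\end{gather*}
Thus $|c(n)|\le\tau(n)$, and $c(p)=1$ for primes $p>y$. For an arithmetic function $f$ write $\|f\|_T^2:=\sum_{n\le T}|f(n)|^2/n$, and let $*$ denote Dirichlet convolution.

\begin{lemma}[Sieve weights]\label{lem:sieve}
We have $\bigl\||c|*|c|\bigr\|_T\ll1$. Uniformly for integers $u\ge1$, we have $\sum_{n\le T}c(un)^2/n\ll\tau(u)^2$.
\end{lemma}
\begin{proof}
From $v_+^{10}=\frac{10!}{2\pi i}\int_{(1)}e^{vz}z^{-11}\dd z$ we get
\[
c(n)=\frac{10!}{2\pi i}\int_{(1)}\prod_{p\mid n}\bigl(1-p^{-z/\log y}\bigr)\frac{e^z}{z^{11}}\dd z .
\]
Hence
\begin{equation}\label{eq:cmaj}
|c(n)|\ll\int_{(1)}f_{|z|}(n)\frac{|dz|}{|z|^{11}},\qquad f_Z(n):=\prod_{p\mid n}\min\Bigl(2,\frac{Z\log p}{\log y}\Bigr).
\end{equation}
Let $Z\ge1$. Splitting at $p=y^{1/Z}$, and using Mertens' estimates and $\log y\asymp L$, we find
\[
\sum_{p\le T}\frac{f_Z(p)^2}p\le4\log Z+O(1).
\]
Moreover $f_Z(p^j)=f_Z(p)\le2$ and $(f_Z*f_Z)(p^j)\le2jf_Z(p)$ for $j\ge1$. Bounding the sums by Euler products over $p\le T$ gives $\|f_Z\|_T\ll Z^2$ and $\|f_Z*f_Z\|_T\ll Z^8$.

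Now $f_{|z|}*f_{|z'|}\le f_Z*f_Z$ with $Z=|zz'|$, and $f_Z(un)\le\tau(u)f_Z(n)$. Both claims follow from \eqref{eq:cmaj} and Minkowski's integral inequality.
\end{proof}

\section{Powers of fractions near integers}\label{sec:count}

For powers of two $U\ge V\ge1$, define the box
\[
\cB(U,V):=\{(u,v):\ U\le u<2U,\ \ V\le v<2V,\ \ u>v,\ \ \gcd(u,v)=1\}.
\]
Put $K:=(U/V)^r\ge1$ and $Q:=UV$. On the box, $x:=(u/v)^r\asymp K$ and $uv\asymp Q$. The following lemma is where the hypothesis $r\ne1$ enters.

\begin{lemma}[Counting lemma]\label{lem:count}
For $H\ge1$, let $\cN(H)$ be the number of $(u,v)\in\cB(U,V)$ with $x\ge\frac32$ and $\|x\|\le x/H$. Then
\[
\cN(H)\ \ll\ \frac{KQ}H+(KQ)^{1/2-1/100}.
\]
\end{lemma}
\begin{proof}
\emph{Case 1: $Q\le K^{19/20}$.} Trivially $\cN(H)\le Q\le(KQ)^{1/2}K^{-1/40}\le(KQ)^{1/2-1/80}$.

\emph{Case 2: $Q\ge K^{21/20}$.} An integer $k$ nearest to $x$ satisfies $k\asymp K$, so it takes $O(K)$ values. Given $k$, the fraction $u/v$ lies within $O(U/(VH))$ of $k^{1/r}$. Distinct fractions from the box are at least $1/(4V^2)$ apart, so each $k$ accounts for $O(1+Q/H)$ of them. Thus $\cN(H)\ll K+KQ/H$. Finally, $K\le(KQ)^{1/2}Q^{-1/42}\le(KQ)^{1/2-1/84}$.

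\emph{Case 3: $K^{19/20}<Q<K^{21/20}$.} Fix $v$ and put $f(u):=(u/v)^r$. Since $r\ne1$, we have $|f''|\asymp\Delta:=K/U^2$ on $[U,2U]$. Since $r\le3$, we have $U^2=QK^{1/r}\ge QK^{1/3}$, and so $\Delta\le K^{-17/60}\le1$. By the second derivative test \cite[Theorem~5.9]{Tit86},
\[
\sum_{U\le u<2U}e(jf(u))\ll U(j\Delta)^{1/2}+(j\Delta)^{-1/2}\qquad(j\ge1).
\]
Apply the Erd\H os--Tur\'an inequality with $J:=\lfloor\Delta^{-1/3}\rfloor$ terms. The number of $u\in[U,2U)$ with $\|f(u)\|\ll K/H$ is then
\[
\ll\frac{UK}H+\frac UJ+U(J\Delta)^{1/2}+\Delta^{-1/2}
\ll U\Bigl(\frac KH+\Delta^{1/3}+K^{-1/2}\Bigr)\ll U\Bigl(\frac KH+K^{-1/11}\Bigr).
\]
Summing over $v$ gives $\cN(H)\ll KQ/H+QK^{-1/11}$. As $Q\le(KQ)^{1/2}K^{1/40}$ and $KQ\le K^{41/20}$, the last term is at most $(KQ)^{1/2-1/40}$.
\end{proof}

\section{The first moment}\label{sec:first}

\subsection{The off-diagonal terms}

For coprime $u>v\ge1$ put
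\[
R(u,v):=\sup_I\Bigl|\sum_{\gamma\in I}(u/v)^{ir\gamma}\Bigr|,
\]
where $I$ runs over the subintervals of $[T,2T]$. By conjugation, $R(u,v)$ also bounds the sums of $(v/u)^{ir\gamma}$.

\begin{proposition}[One box]\label{prop:box}
For powers of two $1\le V\le U\le T$,
\[
\sum_{(u,v)\in\cB(U,V)}\frac{R(u,v)}{\sqrt{uv}}\ \ll\ L^2\bigl(U^{(1+r)/2}V^{(1-r)/2}+U\bigr)+T\,U^{-1/200}.
\]
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:landau} with $x=(u/v)^r$, and note that $(KQ)^{1/2}=U^{(1+r)/2}V^{(1-r)/2}$. The first term of that lemma contributes $\ll L^2(KQ)^{1/2}$. Since $\log(u/v)\ge(u-v)/u$, the second contributes
\[
\ll L\sum_{U\le u<2U}\ \sum_{v<u}\frac{(u/v)^{1/2}}{u-v}\ll L^2U .
\]
In the third term, choose for each pair the power of two $H$ with $H\le\min(T,x/\|x\|)<2H$. That pair is counted by $\cN(H)$. By Lemma~\ref{lem:count}, the third term therefore contributes
\[
\ll\frac{\log2U}{(KQ)^{1/2}}\sum_{H=2^j\le T}H\,\cN(H)\ \ll\ L^2(KQ)^{1/2}+\frac{T\log2U}{(KQ)^{1/100}} .
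\]
This suffices because $KQ\ge U$.
\end{proof}

\subsection{The range $r<3$}

\begin{proposition}[Mollified first moment]\label{prop:first}
Let $0<r<3$ and $r\ne1$. The sum $\cS$ of \eqref{eq:Sdef} satisfies
\[
\cS=\bigl(N(2T)-N(T)\bigr)\sum_{X_1<m\le X_2}\frac{c(m)^2}m+O(T).
\]
In particular $|\cS|\gg TL$.
\end{proposition}
\begin{proof}
Write $s=s_\gamma$ and $t=r\gamma$, so that $\overline{A(s)}=A(1-s)$.

\emph{Removing the gamma factor.} Opening $c(m)$ gives
\[
A(1-s)=\sum_{d\le y}\lambda_d\,d^{s-1}\sum_{X_1/d<j\le X_2/d}j^{s-1}.
\]
By \eqref{eq:reflect} we have $\chi(s)A(1-s)=B(s)+O(yX_1^{-1/2})$, where
\[
B(s):=\sum_{d\le y}\lambda_d\,d^{s-1}\sum_{td/(2\pi X_2)<l\le td/(2\pi X_1)}l^{-s}.
\]
Trivially $M(s)\ll y^{1/2}$ and $A(1-s)\ll X_2^{1/2}L$, while $D_2(s)\ll T^{1/6}L$ by \eqref{eq:weyl}. So \eqref{eq:D1D2} gives
\begin{equation}\label{eq:split}
\zeta(s)M(s)A(1-s)=D_1(s)M(s)A(1-s)+D_2(s)M(s)B(s)+E,
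\end{equation}
where
\[
E\ll T^{-1/4}y^{1/2}X_2^{1/2}L+T^{1/6}y^{3/2}X_1^{-1/2}L\ll\bigl(T^{-\delta/4}+T^{-1/12+7\delta/4}\bigr)L\ll T^{-\delta/4}L .
\]
Thus $E$ contributes $O(T)$ to $\cS$. Let $\cS_1$ and $\cS_2$ be the contributions of the first two terms on the right of \eqref{eq:split}, and put $Y:=T^{1/2+4\delta}$.

\emph{The sum $\cS_1$.} Write $D_1(s)M(s)=\sum b(n)n^{-s}$. Then $b$ is supported on $n\le Y$, we have $|b(n)|\le\tau(n)$, and $b(n)=c(n)$ for $n\le X$. Now
\[
\cS_1=\sum_{X_1<m\le X_2}\sum_n\frac{c(m)b(n)}{\sqrt{mn}}\sum_{T<\gamma\le2T}(m/n)^{ir\gamma}.
\]
The terms $m=n$ give the stated main term. For $m\ne n$, write $\{m,n\}=\{gu,gv\}$ with $u>v$ coprime. The terms belonging to a given $(u,v)$ contribute at most $R(u,v)/\sqrt{uv}$ times the weight $\sum|c(m)b(n)|/g$.

If $u>T^\delta$, this weight is $\ll_\eps u^\eps$ by the divisor bound. If $u\le T^\delta$, then $n\le um\le X$, so $b(n)=c(n)$. By Cauchy--Schwarz and Lemma~\ref{lem:sieve}, the weight is then at most
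\[
2\sum_{g\le T}\frac{|c(gu)c(gv)|}g\ll\tau(u)\tau(v)\ll_\eps u^\eps .
\]

\emph{The sum $\cS_2$.} We have
\[
\cS_2=\sum_{h,d\le y}\sum_{n,l}\frac{\lambda_h\lambda_d}{\sqrt{ndhl}}\sum_\gamma\Bigl(\frac{nd}{hl}\Bigr)^{ir\gamma},
\]
where $\gamma\in(T,2T]$ is subject to
\[
n\le\frac{r\gamma}{2\pi X},\qquad\frac{r\gamma}{2\pi X_2}<\frac ld\le\frac{r\gamma}{2\pi X_1}.
\]
For fixed $n,d,l$ these conditions define an interval. If it is nonempty, then $hl\ll y^2T/X_1\ll T^{1/2+3\delta}$, so that $hl\le Y$, and
\[
\frac{hl}{nd}\ \ge\ \frac{l/d}n\ >\ \frac X{X_2}=T^\delta .
\]
In particular there is no diagonal. Write $hl=gu$ and $nd=gv$ with $u,v$ coprime, so that $u>T^\delta$. The terms belonging to $(u,v)$ contribute at most $R(u,v)/\sqrt{uv}$ times $\sum_{g\le Y}\tau(gu)\tau(gv)/g\ll_\eps u^\eps$.

\emph{Summation.} By Proposition~\ref{prop:box}, all the off-diagonal terms together contribute
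\[
\ll\sum_{V\le U\le Y}U^\eps\Bigl(L^2\bigl(U^{(1+r)/2}+U\bigr)+TU^{-1/200}\Bigr),
\]
where $U,V$ run over powers of two. Since $(1+r)/4=1-25\delta$, we have $Y^{(1+r)/2}\le T^{1-17\delta}$. Also $Y\le T^{0.62}$. The sum is therefore $O(T)$ once $\eps$ is small enough.

For the last assertion, keep only the primes in the main term:
\[
\sum_{X_1<m\le X_2}\frac{c(m)^2}m\ \ge\sum_{X_1<p\le X_2}\frac1p=\log\frac{1-2\delta}{1-4\delta}+o(1).\qedhere
\]
\end{proof}

\subsection{The endpoint $r=3$}

Here we omit the mollifier and smooth the cut-offs. Fix a smooth $w\ge0$ supported in $[1,2]$ with $\int w=1$, and put
\[
A_3(s):=\int w(z)\sum_{zX/8<m\le zX/4}m^{-s}\dd z=\sum_m\frac{\alpha(m)}{m^s}.
\]
Then $0\le\alpha\le1$, the support of $\alpha$ lies in $[X/8,X/2]$, and $\sum\alpha(m)/m=\log2+o(1)$.

\begin{proposition}[Endpoint]\label{prop:three}
For $r=3$, the sum $\cS_3:=\sum_\gamma w(\gamma/T)\,\zeta(s_\gamma)\overline{A_3(s_\gamma)}$ satisfies $|\cS_3|\gg TL$.
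\end{proposition}
\begin{proof}
Apply \eqref{eq:D1D2}, and then \eqref{eq:reflect} for each $z$. By \eqref{eq:weyl} the errors are $O(T^{-1/12}L)$ for each zero. Hence
\begin{multline}\label{eq:S3}
\cS_3=\sum_m\sum_{n\le X}\frac{\alpha(m)}{\sqrt{mn}}\sum_\gamma w\Bigl(\frac\gamma T\Bigr)\Bigl(\frac mn\Bigr)^{3i\gamma}\\
+\sum_l\sum_{n\le X}\frac1{\sqrt{ln}}\sum_{\gamma\ge2\pi Xn/3}w\Bigl(\frac\gamma T\Bigr)\beta\Bigl(\frac\gamma{lX}\Bigr)\Bigl(\frac nl\Bigr)^{3i\gamma}+O(T),
\end{multline}
where $\beta(\xi):=\int_{6\xi/\pi}^{12\xi/\pi}w(z)\dd z$ is a fixed smooth function. In the second sum, every nonzero term has $X/8\le l\le8X$ and $l\ge2n$. So the only diagonal terms are those with $m=n$ in the first sum. They contribute $(\log2+o(1))\sum_\gamma w(\gamma/T)\gg TL$.

In any other term, write the pair $\{m,n\}$ or $\{l,n\}$ as $\{gu,gv\}$ with $u>v$ coprime. Both members are at most $8X$, and one of them is at least $X/8$. For given $(u,v)$, the sum of $1/g$ over the possible $g$ is therefore $O(1)$. Call a box $\cB(U,V)$ with $U\le8X$ \emph{extreme} if $U>XL^{-4}$ and $V\le L^4$.

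The weights attached to $\gamma$ in \eqref{eq:S3} are bounded and have bounded variation. By partial summation, each inner sum is $\ll R(u,v)$. By Proposition~\ref{prop:box}, the boxes that are not extreme contribute
\[
\ll\sum_{U,V}\Bigl(L^2\Bigl(\frac{U^2}V+U\Bigr)+TU^{-1/200}\Bigr)\ll X^2L^{-2}+XL^3+T\ll T .
\]

In an extreme box we have $g\ll L^4$ and $gv\ll L^8$. Hence $gv=n$, and the condition $\gamma\ge2\pi Xn/3$ holds throughout $[T,2T]$. The weights, which are real, then satisfy the hypotheses of Lemma~\ref{lem:smooth}. Also $T^{5/4}\le(u/v)^3\le T^2$. So each inner sum is $\ll(u/v)^{3/2}$, and the box contributes $\ll U^2/V$. The extreme boxes together contribute $\ll X^2=T$.
\end{proof}

\section{The upper bounds}\label{sec:upper}

Cover $(T,2T]$ by the intervals $I_j:=(T+j/L,\,T+(j+1)/L]$ with $0\le j<TL$. Let $\nu_j$ be the number of ordinates in $I_j$, with multiplicity. For a function $F$ holomorphic near the critical line, put $[F]_j:=\sup_{t\in I_j}|F(\frac12+irt)|$. For a $C^1$ function $f$ on an interval $I$ we have
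\begin{equation}\label{eq:gallagher}
\sup_I|f|^2\le\frac1{|I|}\int_I|f|^2+2\int_I|ff'| .
\end{equation}
Consequently
\begin{equation}\label{eq:sobolev}
\sum_j[F]_j^2\ll\int_{rT}^{2rT+3}\Bigl(L\,|F(\tfrac12+it)|^2+L^{-1}|F'(\tfrac12+it)|^2\Bigr)\dd t .
\end{equation}

\begin{lemma}[Zeros]\label{lem:nu}
$\sum_j\nu_j^8\ll TL$.
\end{lemma}
\begin{proof}
Let $S(t):=\frac1\pi\arg\zeta(\frac12+it)$. Fujii \cite{Fuj75} (see \cite[\S9.25]{Tit86}) proved that, uniformly for $0\le h\le1$,
\[
\int_0^{3T}|S(t+h)-S(t)|^8\dd t\ll T\log^4(3+hL).
\]
With the Riemann--von Mangoldt formula this gives $\int_{T-1}^{2T}(N(t+2/L)-N(t))^8\dd t\ll T$. For $t\in I_j-1/L$ the integrand is at least $\nu_j^8$.
\end{proof}

\begin{lemma}[Zeta]\label{lem:zetaM}
We have $\sum_j[\zeta]_j^2\ll TL^2$. If $r<3$, then $\sum_j[\zeta M]_j^2\ll TL$.
\end{lemma}
\begin{proof}
The first bound follows from \eqref{eq:sobolev} and the classical estimates $\int_0^T|\zeta^{(k)}(\frac12+it)|^2\dd t\ll TL^{2k+1}$ for $k=0,1$.

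For the second we use the mean value theorem of Levinson's method (\cite{Con89}; \cite[Lemma~3]{You10}), in the following weak form. Fix $0<\theta<\frac12$ and a real polynomial $P$ with $P(0)=0$ and $P(1)=1$. Put
\[
M_P(s):=\sum_{h\le H^\theta}\frac{\mu(h)}{h^s}P\Bigl(1-\frac{\log h}{\theta\log H}\Bigr).
\]
Then, for large $H$ and uniformly for complex $|z|\le1/\log H$,
\begin{equation}\label{eq:levinson}
\int_{H/3}^{3H/2}|\zeta(\tfrac12+z+it)|^2\,|M_P(\tfrac12+it)|^2\dd t\ll H .
\end{equation}
Take $H=2rT$ and $\theta=\delta/2$. Then $M=M_{x^{10}}$ and $M'=(M_{x^{11}}-M_{x^{10}})\log y$. So \eqref{eq:levinson} with $z=0$ gives $\int|\zeta M|^2\ll T$ and $\int|\zeta M'|^2\ll TL^2$. Cauchy's formula on the circle $|z|=1/\log H$ gives $\int|\zeta'M|^2\ll TL^2$. Insert these into \eqref{eq:sobolev}.
\end{proof}

\begin{lemma}[Test polynomial]\label{lem:A}
If $r<3$, then $\sum_j[A]_j^4\ll TL$. If $r=3$, then $\sum_j[A_3]_j^4\ll TL^2$.
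\end{lemma}
\begin{proof}
For $F(s)=\sum_{n\le T}f(n)n^{-s}$, inequality \eqref{eq:sobolev} and the mean value theorem for Dirichlet polynomials \cite[Theorem~9.1]{IK04} give $\sum_j[F]_j^2\ll TL\|f\|_T^2$. For $F=A^2$ we have $|f|\le|c|*|c|$, and Lemma~\ref{lem:sieve} applies. For $F=A_3^2$ we have $\|f\|_T^2\ll L$, because $f$ is supported on $n\asymp X^2$ and the equation $m_1m_2=m_3m_4$ has $O(X^2\log X)$ solutions in positive integers up to $X$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\mathcal J$ be the set of $j$ such that $I_j$ contains an ordinate $\gamma\le2T$ with $\zeta(s_\gamma)\ne0$. Then $\#\mathcal J\le N_r(T)$. For $r<3$, H\"older's inequality gives
\[
|\cS|\le\sum_{j\in\mathcal J}[\zeta M]_j\,[A]_j\,\nu_j
\le\Bigl(\sum_j[\zeta M]_j^2\Bigr)^{1/2}\Bigl(\sum_j[A]_j^4\Bigr)^{1/4}\Bigl(\sum_j\nu_j^8\Bigr)^{1/8}(\#\mathcal J)^{1/8}.
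\]
By Proposition~\ref{prop:first} and Lemmas~\ref{lem:nu}--\ref{lem:A}, this is \eqref{eq:chain}, which proves (i). For $r=3$ we argue in the same way with $\cS_3$ and Proposition~\ref{prop:three}. This gives
\[
TL\ll(TL^2)^{1/2}(TL^2)^{1/4}(TL)^{1/8}N_3(T)^{1/8},
\]
which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Implied constants may now depend on the $c_j$. Put $Z(u):=\sum_{0<\gamma\le T}e^{i\gamma u}$. We claim that for fixed $c\ne0$ and all $Y\ge1$,
\begin{equation}\label{eq:Zms}
\sum_{Y\le n<2Y}|Z(c\log n)|^2\ll(Y+T)\,TL^2 .
\end{equation}
Let $I$ be any interval of bounded length, and majorise its indicator by a smooth bump. Since $N(t+1)-N(t)\ll\log(t+2)$, we obtain
\[
\int_I|Z|^2\ll\sum_{0<\gamma,\gamma'\le T}\frac1{1+(\gamma-\gamma')^2}\ll TL^2,\qquad\text{and likewise}\qquad\int_I|Z'|^2\ll T^3L^2 .
\]
The points $c\log n$ in \eqref{eq:Zms} lie in an interval of bounded length and are $\gg1/Y$ apart. So the claim follows from \eqref{eq:gallagher} and Cauchy--Schwarz.

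Fix $\eta\in(0,1)$, and put $\Omega:=(2-\eta)L$ and
\[
\Phi(t):=\Bigl(\frac{\sin(\Omega t/2)}{\Omega t/2}\Bigr)^2,\qquad G(t):=\sum_\gamma\Phi(t-\gamma),
\]
the sum running over ordinates of both signs. By RH, $G(t)\ge0$ for real $t$, and $G(t)\ge1$ whenever $\zeta(\frac12+it)=0$. It therefore suffices to bound the average of $G(t)$ over the $N(T)^k$ points $t=c_1\gamma_1+\dots+c_k\gamma_k$.

We have $\int\Phi(t)e^{-itu}\dd t=\frac{2\pi}\Omega(1-|u|/\Omega)_+$. The explicit formula \cite[\S5.5]{IK04} gives
\begin{multline}\label{eq:G}
G(t)=\frac1{2\pi}\int\Phi(t-v)\Bigl(\re\frac{\Gamma'}\Gamma\Bigl(\frac14+\frac{iv}2\Bigr)-\log\pi\Bigr)\dd v+2\re\Phi\bigl(t+\tfrac i2\bigr)\\
-\frac2\Omega\sum_{n\le e^\Omega}\frac{\Lambda(n)}{\sqrt n}\Bigl(1-\frac{\log n}\Omega\Bigr)\cos(t\log n).
\end{multline}
As $t\ll T$, Stirling's formula shows that the first term is at most $(L+O(1))/\Omega$.

The second term is $\ll T^{1-\eta/2}/(1+t^2)$. For fixed $\gamma_2,\dots,\gamma_k$, the sum of $1/(1+t^2)$ over $\gamma_1$ is $O(L)$. So this term has average $O(T^{-\eta/2})$.

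The average of $n^{it}$ is $N(T)^{-k}\prod_jZ(c_j\log n)$. Since $k\ge2$, its modulus is at most $N(T)^{-2}\bigl(|Z(c_1\log n)|^2+|Z(c_2\log n)|^2\bigr)$. By \eqref{eq:Zms}, the third term of \eqref{eq:G} therefore has average
\[
\ll\frac1\Omega\sum_{Y=2^j\le e^\Omega}\frac{\log2Y}{\sqrt Y}\Bigl(1+\frac YT\Bigr)\ll\frac1L+T^{-\eta/2}.
\]
Hence the average of $G$ is at most $1/(2-\eta)+o(1)$. Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\section{Relation to earlier methods; limits}\label{sec:remarks}

\subsection{Earlier methods}
Mollified moments over zeros were used to prove nonvanishing by Conrey, Ghosh and Gonek \cite{CGG86}. Pairing an $L$-function with a piece of its own Dirichlet series and then applying H\"older's inequality is the pattern of Rudnick and Soundararajan \cite{RS05}. What matters here is the position of that piece, near $\sqrt T$. Formula \eqref{eq:reflect} is the reflection principle familiar from the work of Huxley and Jutila on large values. The contour integral in Lemma~\ref{lem:sieve} is the usual treatment of smoothed sieve weights, as in \cite{GPY09}. The spacing of Farey fractions plays the same role in Case~2 of Lemma~\ref{lem:count} as in \cite{LR15,GKKV26}.

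Theorem~\ref{thm:B} is an analogue of the bound for arithmetic progressions that follows from \cite{FSZ09}. The constant $\frac12$ arises because the prime sum in \eqref{eq:G} can be controlled up to $T^{2-\eta}$.

\subsection{Limits}
The following comments are informal and are not used above.

(a) \emph{The plain first moment.} The sum $\sum_\gamma\zeta(\frac12+2i\gamma)$ contains the term $\sum_\gamma\chi(\frac12+2i\gamma)$. Stationary phase relates this term to $\sum_{k\le x}\Lambda(k)e(\sqrt k)$ with $x\asymp T^2$. A power saving would require an exponent below $\frac34$ for that sum, which is a problem of the kind isolated in Hypothesis~S of \cite{ILS00}. The sum \eqref{eq:Sdef} avoids it.

(b) \emph{The threshold $r=3$.} The first term of $\zeta$, paired with a term $m\approx\sqrt T$ of $A$, detects the primes within about $m^r/T$ of $m^r$. We bound their number and exploit no cancellation, which costs $T^{(r+1)/4}$ in total. Moving $A$ away from $\sqrt T$ reduces this cost at one end of the series and increases it at the other. To pass $r=3$ by this route one would need an asymptotic formula, with a power saving on average over $m$, for the primes in these intervals.

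\end{document}
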